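# The Noether number of a finite group and its largest element order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(G)$ be the largest order of an element of a finite group $G$. We prove that the Noether number and the separating Noether number of every finite group lie between $m(G)$ and $m(G)|G|^{o(1)}$. For the symmetric group $S_n$, both are $\exp((1+o(1))\sqrt{n\log n})$. For $p$-groups, both equal the exponent up to a factor $O(\log^3|G|)$.

## 1. Introduction

We work over $\mathbb C$. The *Noether number* $\beta(G)$ is the least $d$ such that, for every finite-dimensional representation of $G$, the invariants of degree at most $d$ generate the invariant ring. The *separating Noether number* $\beta_{\rm sep}(G)\le\beta(G)$ is the least $d$ such that they always separate orbits. Noether proved that $\beta(G)\le |G|$. We determine how large these numbers really are, up to a factor $|G|^{o(1)}$.

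**Previous results.** Schefler [Sc] computed $\beta_{\rm sep}$ for abelian groups of rank two. After work of Schefler, Zhao and Zhong [SZZ], Huang [Hu] computed it for all abelian groups. For non-abelian groups, exact values are known only for small groups and a few special families (see [DS]), and the general upper bounds have remained close to $|G|$.

* Cziszter and Domokos [CD] classified the groups with $\beta(G)\ge|G|/2$.
* Hegedűs, Maróti and Pyber [HMP] proved that $|G|/\beta(G)$ is bounded if and only if $G$ has a characteristic cyclic subgroup of bounded index. Their results give $\beta(G)\le m(G)^{0.1}|G|^{0.9}$ for solvable groups, $\beta(G)\le|G|^{39/40}$ for simple groups of Lie type, and $\beta(A_n)\le 2^{-n/10}|A_n|$. They left open whether $\beta(A_n)\le|A_n|^{1-\varepsilon}$ for some fixed $\varepsilon>0$.
* For the Heisenberg group $H_p$ of order $p^3$, with $p\ge5$, Cziszter [Cz] proved that $\beta(H_p)<p^2$.

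**New results.**

**Theorem A.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every finite group $G$ satisfies*
$$m(G)\le\beta_{\rm sep}(G)\le\beta(G)\le C_\varepsilon\, m(G)\,|G|^{\varepsilon}.$$

**Theorem B.** *Every $G\le S_n$ satisfies $\beta(G)\le m(S_n)\exp(O(\sqrt n\log\log n))$. In particular, for $G=S_n$ and $G=A_n$,*
$$\log\beta_{\rm sep}(G)\sim\log\beta(G)\sim\sqrt{n\log n}.$$

**Theorem C.** *A group $G$ of order $p^n$, nilpotency class $c$ and exponent $e$ satisfies $\beta(G)\le cn^2e+1$. Moreover, $\beta(H_p)\le12p-8$.*

**Corollary D.**

1. *There is an absolute constant $C$ such that every finite group $G$ has a characteristic cyclic subgroup of index at most $(|G|/\beta(G))^C$.*
2. *For alternating groups, and for simple groups of Lie type of bounded rank, $\beta(G)=m(G)^{1+o(1)}$.*
3. *Uniformly for $q\mid p-1$, we have $\beta(C_p\rtimes C_q)=p^{1+o(1)}$.*

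Part 1 answers, in characteristic zero, an open question from [HMP, §1]. It is shown there that a bound $\beta(A_n)\le|A_n|^{1-\varepsilon}$ suffices, and Theorem B supplies one. Parts 2 and 3 follow from Theorems A and B, since $|G|\le m(G)^{O(1)}$ in the non-alternating cases.

Part 2 answers [HMP, Question 1], whether $\beta(G)\le m(G)^2$ for simple $G$, for all large groups in these families. Part 3 gives the exponent predicted by Pawale's conjecture $\beta(C_p\rtimes C_q)=p+q-1$ for prime $q$. The previous general bound for prime $q$ was $O(p\sqrt q)$ [CD, HMP].

The constant $C_\varepsilon$ is ineffective. Theorems A and B depend on the classification of finite simple groups through [HS] and [Ma].

**Method.** We reformulate degree bounds in terms of multilinear forms on $\mathbb CG$, and maximize such a form in a specially chosen norm. Group elements that move the maximizer appreciably then make exponentially small contributions. This reduces the problem to a section of $G$ (§4). We treat nilpotent groups in §5 and permutation groups in §6. The structure theorem for approximate groups reduces the general case to these two (§7).

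**Notation.** Put $\ell=\lceil\log_2|G|\rceil+2$. Chains of subgroups of $G$ have length less than $\ell$, and $G$ has at most $2^{\ell^2}$ subgroups. Let $V=\mathbb CG$, with the left action of $G$ and the Euclidean norm $|\cdot|$. For $K\le G$, let $\pi_K$ be the orthogonal projection onto the fixed space $V^K$. Then
$$\mathbb E_{g\in K}|gv-v|^2=2|v-\pi_Kv|^2. \tag{1}$$

## 2. Averaging operators and $p$-groups

We identify a function $f:G^d\to\mathbb C$ with its multilinear extension to $V^d$. For $S\subseteq[d]$, let $g^Sx$ be obtained from $x$ by multiplying the coordinates in $S$ on the left by $g$. Put
$$T_Sf(x)=\mathbb E_{g\in G}f(g^Sx).$$

**Lemma 2.1.** *We have $m(G)\le\beta_{\rm sep}(G)$. If $f=0$ is the only function on $G^d$ with $T_Sf=0$ for all $S\neq\emptyset$, then $\beta(G)\le d$.*

*Proof.* An element of order $m$ has an eigenvector in $V$ whose eigenvalue has order $m$. No invariant of degree less than $m$ separates this vector from $0$.

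For the second claim, let $R$ be the coordinate ring of a representation and let $a_1,\dots,a_d\in R_+$. Let $\tau$ be a linear functional on $R$ vanishing on $R_+^GR$. The function $f(x)=\tau(\prod_i x_ia_i)$ is killed by every $T_S$ with $S\ne\emptyset$, so $f=0$. Hence $R_+^d\subseteq R_+^GR$. Averaging over $G$ shows that homogeneous invariants of degree greater than $d$ lie in $(R_+^G)^2$. ∎

**Proof of Theorem C.** The argument is a non-commutative relative of Olson's group-ring computation of the Davenport constant. Assume $G\neq1$. Let $\mathfrak a$ be the augmentation ideal of $\mathbb ZG$, and let $t$ be least with $\mathfrak a^t\subseteq p\mathbb ZG$. Put
$$z=\sum_{g\in G}(1-g)^{\otimes d}\in\mathbb Z[G^d].$$
Then $z^t\in(\mathfrak a^t)^{\otimes d}\subseteq p^d\,\mathbb Z[G^d]$.

Suppose $f\ne0$ is killed by all $T_S$ with $S\neq\emptyset$. Expanding $z$ gives $f(zx)=p^nf(x)$. So $p^{nt-d}$ is an eigenvalue of an integer matrix, which forces $d\le nt$. By Lemma 2.1, $\beta(G)\le nt+1$.

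By Jennings' theorem [Je], with Lazard's formula for the dimension subgroups,
$$t=1+(p-1)\sum_i i\log_p[D_i:D_{i+1}],\qquad D_i=\prod_{jp^k\ge i}\gamma_j(G)^{p^k}.$$
Since $D_i=1$ for $i>ce/p$, we get $t\le cne$. For $H_p$ we get $t=4p-3$. ∎

## 3. A stable version of the Noether number

Let $B(G)$ be the least $d\ge1$ such that every $f:G^d\to\mathbb C$ has a nonempty $S$ with
$$\|f\|_\infty\le2^{|S|}\|T_Sf\|_\infty .$$
By Lemma 2.1, $\beta(G)\le B(G)$. We will prove Theorems A and B for $B(G)$.

**Lemma 3.1.**

(a) *Let $\lambda\ge1$. If every $f$ on $G^d$ has a nonempty $S$ with $\|f\|_\infty\le2^{\lambda|S|}\|T_Sf\|_\infty$, then $B(G)\le2\lambda d$.*

(b) *If $d\ge2B(G)$, every $f$ on $G^d$ has an $S$ with $|S|>d/2$ and $\|f\|_\infty\le2^d\|T_Sf\|_\infty$.*

(c) *If $H$ is a section of $G$, then $B(H)\le B(G)$.*

(d) *If $N\trianglelefteq G$, then $B(G)\le64B(N)B(G/N)$.*

*Proof.* (a) Split $\lceil\lambda\rceil d$ coordinates into $d$ equal blocks $I_j$. If $|f|$ is maximal at $x$, apply the hypothesis to $(g_j)\mapsto f(g_1^{I_1}\cdots g_d^{I_d}x)$.

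(b) Apply the definition repeatedly to $B(G)$ coordinates that have not yet been averaged, freezing the others at a maximum point. This gives disjoint sets $S_1,\dots,S_r$ whose union $S$ has size greater than $d-B(G)$, and
$$\|f\|_\infty\le2^{|S|}\|T_{S_r}\cdots T_{S_1}f\|_\infty.$$
Now use $T_{S_r}\cdots T_{S_1}=T_{S_r}\cdots T_{S_1}T_S$.

(c) Inflate functions from a quotient, and extend them by zero from a subgroup. Neither operation increases $\|T_Sf\|_\infty$.

(d) Take $d_2=2B(G/N)$ blocks of $d_1=2B(N)$ coordinates. Applying (b) for $N$ in each block gives sets $S_j$ with $|S_j|>d_1/2$ such that $f_1=\prod_jT^N_{S_j}f$ satisfies $\|f\|_\infty\le2^{d_1d_2}\|f_1\|_\infty$. Here $T^N$ denotes averaging over $N$.

Let $|f_1|$ be maximal at $x$. The function $(g_j)\mapsto f_1(\prod_j g_j^{S_j}x)$ factors through $(G/N)^{d_2}$. By (b), there is a union $S$ of more than half of the $S_j$ with $\|f_1\|_\infty\le2^{d_2}\|T_Sf_1\|_\infty$. Since $N$ is normal, $T_S$ commutes with each $T^N_{S_j}$. So $\|f\|_\infty\le2^{8|S|}\|T_Sf\|_\infty$, and (a) applies. ∎

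The number $B(G)$ is finite. Indeed, if $G=\{g_1,\dots,g_d\}$, expanding the Fogarty–Benson identity $\sum_g f\big((x_i-gg_i^{-1}x_i)_i\big)=0$ verifies the hypothesis of (a) with $\lambda=d$.

## 4. Localization

A *test set* is a compact $G$-invariant set $\mathcal U\subset V$ whose absolutely convex hull lies between the Euclidean balls of radii $1$ and $2$. Let $\|\cdot\|_{\mathcal U}$ be the norm with this hull as its unit ball. Call $u\in\mathcal U$ *active* if some nonzero linear functional attains its maximum modulus on $\mathcal U$ at $u$. Put
$$\delta_u(g)=1-\|(u+gu)/2\|_{\mathcal U}\ \ge0 .$$

Let $H$ be a finite group and $1\in E\subseteq H$. Call $(H,E)$ *$(d,\lambda)$-tame* if every $F:H^d\to\mathbb C$ satisfying
$$|F(1,\dots,1)|=1,\qquad|F(x)|\le2^{-\lambda\,\#\{j:\,x_j\notin E\}} \tag{2}$$
has a set $J\subseteq[d]$ with $|J|\ge d/8$ and $\|T_JF\|_\infty\ge2^{-\lambda d}$.

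**Proposition 4.1.** *Fix a test set, $d\ge1$, $\lambda\ge\ell$ and $0<\delta\le1$. Suppose that for every finite family $u_1,\dots,u_D$ of active vectors there are a set $I\subseteq[D]$ with $|I|\ge D/2$, subgroups $K\trianglelefteq H\le G$, and a union $E$ of $K$-cosets with $K\subseteq E\subseteq H$, such that*

1. *$K$ fixes $u_i$ for all $i\in I$;*
2. *$\sum_{i\in I}\delta_{u_i}(g)\ge\delta D$ for all $g\in G\setminus E$;*
3. *$(H/K,E/K)$ is $(d,\lambda)$-tame.*

*Then $B(G)\ll\ell\lambda d/\delta$.*

*Proof.* Let $D=\lceil512\lambda d/\delta\rceil$ and let $f\neq0$ be a function on $G^D$. Scale $f$ so that the maximum of $|f|$ on $\mathcal U^D$ is $1$, attained at $(u_1,\dots,u_D)$. Then the $u_i$ are active and $\|f\|_\infty\le1$. Choose $I,H,K,E$ as in the hypothesis.

For $x\in G^d$ define $F(x)=f(y_1,\dots,y_D)$, where
$$y_i=\frac1d\sum_{j=1}^d\frac{u_i+x_ju_i}2\quad(i\in I),\qquad y_i=u_i\quad(i\notin I).$$
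Then $|F(1,\dots,1)|=1$, and by condition 2,
$$|F(x)|\le\prod_{i\in I}\Big(1-\frac1d\sum_j\delta_{u_i}(x_j)\Big)\le e^{-512\lambda\,\#\{j:\,x_j\notin E\}}.$$

The restriction of $F$ to $H^d$ factors through $(H/K)^d$. So there are $J$ with $|J|\ge d/8$ and $x\in H^d$ such that $|\sum_{h\in H}F(h^Jx)|\ge2^{-\lambda d}$. For $g\notin H$ we have $|F(g^Jx)|\le e^{-64\lambda d}$. Since $4|G|\le2^\lambda$, it follows that
$$\big|\mathbb E_{g\in G}F(g^Jx)\big|\ge2\cdot2^{-2\lambda d}. \tag{3}$$

Independently for each $i\in I$, choose $z_i=u_i$ with probability $1/2$, and $z_i=x_ju_i$ with probability $1/(2d)$ for each $j$. Put $z_i=u_i$ for $i\notin I$. Let $S$ be the set of $i$ that chose an index $j\in J$. By multilinearity, the average in (3) is the expectation of $T_Sf(z)$, and $|T_Sf(z)|\le1$ always.

Since $\mathbb E|S|\ge D/32$, Chernoff's bound gives $\Pr(|S|<D/64)\le e^{-D/256}\le2^{-2\lambda d}$. So some outcome has $|S|\ge D/64$ and $|T_Sf(z)|\ge2^{-2\lambda d}\ge2^{-D}$. Each $z_i$ has $1$-norm at most $2|G|^{1/2}\le2^{\ell-1}$. Therefore
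$$\|T_Sf\|_\infty\ge2^{-\ell D}\ge2^{-64\ell|S|}\|f\|_\infty .$$
Apply Lemma 3.1(a). ∎

**Lemma 4.2.** *Given subgroups $H_i,K_i\le G$ for $i\in[D]$, there is $I\subseteq[D]$ with $|I|\ge D/2$ and the following property. Every $g\notin\bigcap_{i\in I}H_i$ lies outside $H_i$ for at least $D/(4\ell)$ indices $i\in I$, and the same holds for the $K_i$.*

*Proof.* Start with $I=[D]$. If some $g$ violates the property, delete the fewer than $D/(4\ell)$ indices concerned. One of the two intersections grows, so this happens fewer than $2\ell$ times. ∎

**Corollary 4.3.** *Let $0<\delta\le1$. Suppose that each active $u$ has a subgroup $H_u$ with $\delta_u(g)\ge\delta$ for all $g\notin H_u$. For a finite nonempty family of active vectors, let $H=\bigcap H_u$, and let $K$ be the largest normal subgroup of $H$ fixing all these vectors. Then*
$$B(G)\ll\ell^3\delta^{-1}\max B(H/K),$$
*where the maximum is over all such families.*

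*Proof.* Apply Proposition 4.1 with $E=H$, $\lambda=\ell$, $d=2\max B(H/K)$, and $\delta/(4\ell)$ in place of $\delta$. The hypotheses hold by Lemmas 4.2 and 3.1(b). ∎

We now construct test sets that favour vectors with large stabilizers. Let $\mathcal K$ be a conjugation-invariant family of subgroups that includes the trivial group. Let $w:\mathcal K\to[0,\infty)$ be conjugation-invariant, with $w(1)=0$. Take $0<\theta\le1/2$ such that $r_K:=1-\theta w(K)\ge1/2$ for all $K\in\mathcal K$. Call $v\in V$ *admissible* if $|\pi_Kv|^2\le r_K$ for all $K\in\mathcal K$.

**Lemma 4.4.** *Suppose that*
$$|\pi_Kv|^2+|\pi_{K'}v|^2\le2r_K-\theta \tag{4}$$
*for all admissible $v$ and all distinct conjugates $K,K'\in\mathcal K$. Then there is a test set in which each active $u$ is fixed by some $K_u\in\mathcal K$ with the following properties.*

(a) *$\delta_u(g)\ge\theta/4$ for $g\notin N_G(K_u)$, and $\delta_u(g)\ge\theta|gu-u|^2/32$ for all $g$.*

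(b) *If $L\le N_G(K_u)$, $LK_u\in\mathcal K$ and $w(LK_u)\ge w(K_u)+1$, then $\mathbb E_{g\in L}|gu-u|^2\ge2\theta$.*

*Proof.* Let $\mathcal U=\bigcup_{K\in\mathcal K}\{u\in V^K:|u|^2=1/r_K\}$. The dual unit ball is the set of admissible vectors. Let $u$ be active, lying in the piece indexed by $K=K_u$.

(a) If $K'=gKg^{-1}\ne K$, then for admissible $v$, inequality (4) gives
$$|\langle(u+gu)/2,v\rangle|\le r_K^{-1/2}\,\frac{|\pi_Kv|+|\pi_{K'}v|}{2}\le1-\theta/4.$$
If $K'=K$, then $u+gu\in V^K$, so
$$\|(u+gu)/2\|_{\mathcal U}\le\frac{|u+gu|}{2|u|}\le1-\frac{|gu-u|^2}{16}.$$
Since $|gu-u|^2\le8$, both claims follow.

(b) As $u$ is active, some admissible $v$ has $\langle u,v\rangle=1$. Equality in Cauchy–Schwarz gives $\pi_Kv=r_Ku$. Hence $r_K^2|\pi_{LK}u|^2\le r_K-\theta$, and so $|u-\pi_{LK}u|^2\ge\theta$. Now use (1). ∎

## 5. Nilpotent groups

**Proposition 5.1.** *If $G$ is nilpotent of class at most $c$ and has exponent $e$, then $B(G)\le e\,\ell^{O_c(1)}$.*

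Lemma 3.1(d) would lose a factor $e$ for each abelian layer of $G$. The next lemma allows us to pay this factor only once.

**Lemma 5.2.** *Let $4|H|\le2^\ell$, and let $1\le t\le2^\ell$ be an integer. Let $A\trianglelefteq H$ be abelian of exponent at most $t^2$, and let $1\in E\subseteq H$. Suppose that*

1. *$E$ contains no nontrivial subgroup of $A$;*
2. *each $g\in H\setminus A$ satisfies $g^kE\cap E=\emptyset$ for some $1\le k\le t$.*

*Then $(H,E)$ is $(2Ct^2\ell^8,\,C\ell^2)$-tame, where $C$ is a sufficiently large absolute integer.*

*Proof.* Put $\tau=Ct^2\ell^5$, $b=\tau\ell^3$, $d=2b$ and $\lambda=C\ell^2$. Let $F$ satisfy (2).

Write the character group $\widehat A$ additively. A vector $v\in\mathbb CH$ has *weight* $\chi$ if $av=\chi(a)v$ for all $a\in A$. Given $(\chi_1,\dots,\chi_b)\in\widehat A^{\,b}$ and a subgroup $\Lambda\le\widehat A$, let $o(\Lambda)=\#\{j:\chi_j\notin\Lambda\}$. Call the sequence *spread* if
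$$o(\Lambda)\ge\tau\,(\log_2[\widehat A:\Lambda])^2\quad\text{for all }\Lambda.$$
Let $M$ be the maximum of $|F(v_1,\dots,v_b,y_1,\dots,y_b)|$ over unit vectors such that the $v_j$ are weight vectors whose weights form a spread sequence.

*Step 1: such tuples exist, and $M\ge2^{-2\ell b}$.*

We construct a tensor $Z\in(\mathbb CH)^{\otimes\ell}$. Given $\chi_1,\dots,\chi_{j-1}$, put $z_j=1$ if they generate $\widehat A$. Otherwise, use condition 1 to choose $a\in A\setminus E$ in their common kernel, and put $z_j=1-a$. Let $z_{j,\chi}$ be the component of $z_j$ of weight $\chi$; it has $1$-norm at most $2$. Define
$$Z=\sum_{\chi_1,\dots,\chi_\ell}z_{1,\chi_1}\otimes\dots\otimes z_{\ell,\chi_\ell}.$$

The weights occurring in $1-a$ are nontrivial on $a$. So in every nonzero term, $\chi_1,\dots,\chi_\ell$ generate $\widehat A$. The terms have total $1$-norm at most $(2|A|)^\ell\le2^{\ell^2}$. Summing over $\chi_\ell,\chi_{\ell-1},\dots$ in turn shows that $Z$ agrees with $1^{\otimes\ell}$ on $E^\ell$. Therefore (2) gives
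$$\big|F(Z^{\otimes b/\ell}\otimes1^{\otimes b})-F(1,\dots,1)\big|\le(1+2^{\ell^2-\lambda})^{b/\ell}-1\le1/2.$$
Each nonzero term of $Z^{\otimes b/\ell}$ has $o(\Lambda)\ge b/\ell=\tau\ell^2$ for all proper $\Lambda$, so its weights are spread. Hence $M\ge2^{-\ell b-1}$.

Fix a maximizer $(v,y)$, with weights $\chi_1,\dots,\chi_b$. Put $Y(g)=\big((y_j+gy_j)/2\big)_{j\le b}$.

*Step 2: if $g\notin A$, then $\prod_j|(y_j+gy_j)/2|\le1/(2|H|)$.*

Write $y_j=y_j'+y_j''$, where $y_j'$ is the restriction of $y_j$ to $E$, and expand $F(v,y)$. By (2), the terms with at least $b/1000$ factors $y_j''$ contribute at most $2^{-\lambda b/1000}|H|^b\le M/2$ in total. There are at most $\exp(0.01b)$ other terms.

Suppose that $|y_j'|<0.9$ for more than $b/2$ indices. By maximality, each of those other terms then has modulus at most $0.9^{0.499b}M\le \exp(-0.05b)M$. This contradicts $|F(v,y)|=M$.

So at least $b/2$ indices have $|y_j'|\ge0.9$. For these, condition 2 gives $|g^ky_j-y_j|\ge|y_j'|-|y_j''|\ge0.4$, whence $|gy_j-y_j|\ge0.4/t$. The product in question is thus at most $\exp(-0.01b/t^2)\le1/(2|H|)$.

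*Step 3: every $\xi\in\widehat A$ equals $\sum_{j\in S}\chi_j$ for some $S\subseteq[b]$ with $|S|\ge b/4$ and*
$$\big|\#\{j\in S:\chi_j\notin\Lambda\}-o(\Lambda)/2\big|\le\tau/2\quad\text{for all }\Lambda. \tag{5}$$

By Hoeffding's inequality and a union bound over $\Lambda$, some set $S_0$ of size at least $b/4$ satisfies (5) with $\tau/4$ on the right. The terms outside $S_0$ then still generate $\widehat A$ after fewer than $\tau/4$ of them are removed.

We use a standard sumset argument, choosing terms outside $S_0$ one at a time. Let $\Sigma$ be the set of subset sums of the terms chosen so far. If $|\Sigma|\le|A|/2$, averaging gives a $\zeta\in\widehat A$ with $|(\Sigma+\zeta)\setminus\Sigma|\ge|\Sigma|/2$. This $\zeta$ is a sum of at most $t^2\ell$ unused terms, with repetition allowed. So some unused term enlarges $\Sigma$ by a factor at least $1+1/(2t^2\ell)$.

After at most $2t^2\ell^2$ choices, $|\Sigma|>|A|/2$. Doing this twice gives at most $4t^2\ell^2<\tau/4$ terms whose subset sums cover $\widehat A$. Add a suitable subset of them to $S_0$.

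*Step 4: if $S$ satisfies (5), then the weights of $g^Sv$ are spread for every $g\in H$.*

Fix $\Lambda$, and put $\Lambda'=g^{-1}\Lambda$ and $r=\log_2[\widehat A:\Lambda]$. If $\Lambda'=\Lambda$, the count $o(\Lambda)$ does not change. Otherwise $s=\log_2[\Lambda:\Lambda\cap\Lambda']\ge1$, and the new count is at least
$$\frac{o(\Lambda)+o(\Lambda')}2-\tau\ \ge\ \frac{o(\Lambda\cap\Lambda')+o(\Lambda+\Lambda')}2-\tau\ \ge\ \tau(r^2+s^2-1)\ \ge\ \tau r^2.$$

*Step 5: conclusion.*

Since $|F(v,Y(1))|=M$, Fourier inversion on $A$ gives a $\xi$ with $|\sum_{a\in A}\xi(a)F(v,Y(a))|\ge M$. Choose $S$ for this $\xi$ by Step 3, and consider
$$\sum_{g\in H}F(g^Sv,Y(g)).$$
The terms with $g\in A$ have a sum of modulus at least $M$. By Steps 2 and 4, each other term has modulus at most $M/(2|H|)$. So the whole sum has modulus at least $M/2$.

Expanding $Y(g)$, we find $J\supseteq S$ with $|T_JF(v,y)|\ge M/(2|H|)$. Then $|J|\ge d/8$ and $\|T_JF\|_\infty\ge M/(2|H|^{b+1})\ge2^{-\lambda d}$. ∎

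**Lemma 5.3.** *Let $A=\langle Y\rangle\le G$ be nilpotent of class at most $c$ and exponent at most $t^2$. Every element of $A$ is a product of $O_c(\ell)$ powers of elements of $Y$. Every element of $[A,A]$ is a product of $O_c(\ell)$ powers $y^k$ with $y\in Y$ and $|k|\le t$.*

*Proof.* The quotient $\gamma_j(A)/\gamma_{j+1}(A)$ is generated by at most $\ell$ commutators $[y_1,\dots,y_j]$, which are multilinear modulo $\gamma_{j+1}(A)$. For $j\ge2$ and $0\le a_0,a_1<t$, the $(a_1t+a_0)$-th power of such a commutator is congruent to
$$[y_1^{a_1},y_2^t,y_3,\dots,y_j]\,[y_1^{a_0},y_2,\dots,y_j].$$
Descend the lower central series. ∎

**Proof of Proposition 5.1.** Let $1=Z_0\le\dots\le Z_c=G$ be the upper central series. Put $R=C_c\ell^3$, with $C_c$ sufficiently large. Let $\mathcal K$ consist of all subgroups, and put
$$w(K)=\sum_{j=1}^cR^{c-j}\log_2|K\cap Z_j|,\qquad\theta=\frac1{4\ell R^c}.$$

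We first verify (4). If it fails for $K'=K^g\ne K$, then $|\pi_Kv|^2$ and $|\pi_{K'}v|^2$ both exceed $r_K-\theta$. Let $j$ be least with $K\cap Z_j\ne K'\cap Z_j$; thus $j\ge2$. Then $w(K)-w(K\cap K')\le2\ell R^{c-j}$. So $y=\pi_{K\cap K'}v$ has squared distance at most $3\theta\ell R^{c-j}$ from each of $V^K$ and $V^{K'}$. For $L=\langle K,K'\rangle$, Lemma 5.3 and (1) now give
$$|\pi_Lv|^2\ge r_K-O_c(\theta\ell^3R^{c-j}).$$
On the other hand, some $x\in K\cap Z_j$ has $x^g\notin K$, and then $x^{-1}x^g\in(L\cap Z_{j-1})\setminus K$. Hence $r_L\le r_K-\theta R^{c-j+1}$. This contradicts admissibility, so Lemma 4.4 applies.

Given active vectors $u_1,\dots,u_D$, apply Lemma 4.2 to the groups $N_G(K_{u_i})$ and $K_{u_i}$. Call the resulting intersections $H_0$ and $K$, so that $K\trianglelefteq H_0$. Define a symmetric, subadditive function vanishing on $K$ by
$$\nu(g)=\Big(\frac1D\sum_{i\in I}|gu_i-u_i|^2\Big)^{1/2}.$$
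If $L\le H_0$ is not contained in $K$, Lemmas 4.2 and 4.4(b) give $\mathbb E_{g\in L}\nu(g)^2\ge\theta/(2\ell)$. Therefore
$$\text{every subgroup of }H_0\text{ on which }\nu<\theta/\ell\text{ lies in }K. \tag{6}$$

Put $\eta=\theta/R$ and $t=\lceil\sqrt e\,\rceil$. Define
$$E=\{g\in H_0:\nu(g)\le\eta\},\quad H=\langle E\rangle,\quad Y=\{y\in H:\nu(y^k)\le2\eta\text{ for }1\le k\le t\}.$$
Let $A\supseteq K$ be the normal closure of $Y$ in $H$. The subgroups generated by the conjugates of $Y$ under $E^i$ increase strictly with $i$ until they are normal. So $A$ is generated by the conjugates of $Y$ under $E^\ell$. By Lemma 5.3, $\nu=O_c(\ell^2\eta)<\theta/\ell$ on $[A,A]$. Thus $A/K$ is abelian by (6).

Lemma 5.2 applies to $H/K$, $A/K$ and $E/K$. Its first condition follows from (6), and its second from $Y\subseteq A$. By Lemmas 4.2 and 4.4(a), condition 2 of Proposition 4.1 holds with $\delta=\theta\eta^2/32$. That proposition gives $B(G)\le e\,\ell^{O_c(1)}$. ∎

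## 6. Permutation groups

**Proposition 6.1.** *If $G\le S_n$, then $\log B(G)\le\log m(S_n)+O(\sqrt n\log\log n)$.*

This implies Theorem B, by Lemma 2.1, Landau's theorem $\log m(S_n)\sim\sqrt{n\log n}$, and the inequality $m(A_n)\ge m(S_n)/2$.

Let $n$ be large. In this section $Q$ denotes a quantity $\exp((\log n)^{O(1)})$, not always the same. Put $W=n^{1+\log_2n}$. A *giant* is a group $A_k$ or $S_k$, in its natural action, of order greater than $W$. A *small* group is a non-affine primitive group of order at most $W$. We use three known facts.

* A transitive group of degree at most $n$ has diameter at most $Q$ with respect to every generating set (Helfgott–Seress [HS]).
* By Maróti [Ma], a primitive group of degree $k$ is a subgroup of $S_m\wr S_r$ containing $A_m^r$ and acting on $r$-tuples of $j$-subsets, or is one of four Mathieu groups, or has order less than $k^{1+\log_2k}$. Consequently, a primitive non-giant of degree $k\le n$ and order greater than $W$ has a faithful action of degree at most $k/2$.
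* A non-affine primitive group has at most two minimal normal subgroups, and they are perfect and transitive.

The next lemma uses the commutator method of Babai and Seress.

**Lemma 6.2.** *Let $H=\langle X\rangle\le S_n$. Suppose that $F\le H$ is perfect, is transitive on an $H$-orbit $\Delta$, and is trivial outside $\Delta$. Then every element of $F$ is a word of length at most $Q$ in $X^{\pm1}$.*

*Proof.* Let $Q_0$ be the Helfgott–Seress bound. For a set $\mathcal O$ of other orbits, let $h(\mathcal O)$ be the word length needed to match any element of $F$ on $\Delta$ while acting trivially on the orbits in $\mathcal O$. Thus $h(\emptyset)\le Q_0$.

The kernel of $H$ on one other orbit has Schreier generators of length at most $2Q_0+1$. It contains $F$, so it is transitive on $\Delta$. Hence $h(\mathcal O)\le(2Q_0+1)Q_0$ when $|\mathcal O|=1$.

Every element of $F$ is a product of at most $Q_0$ commutators in $F$. So $h(\mathcal O_1\cup\mathcal O_2)\le4Q_0\max(h(\mathcal O_1),h(\mathcal O_2))$. Bisect the set of other orbits repeatedly. ∎

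In the next two lemmas, $G=P_0\times P_1\times\dots\times P_q$ acts on a disjoint union of at most $n$ points. The group $P_0$ is arbitrary. Each $P_i$ with $i\ge1$ is small or a giant, of degree $k_i$. Put $s_i=\lceil3k_i/4\rceil$. Call a subgroup *special* if, for some $i\geq 1$, it is either

* a minimal normal subgroup of a small $P_i$, or
* a subgroup $\operatorname{Alt}(\Delta)$ of a giant $P_i$, with $|\Delta|>s_i$.

For $H\le G$, let $H^*$ be generated by the special subgroups contained in $H$.

**Lemma 6.3.** *There is $H\le G$ with $B(G)\le Q\,B(H/H^*)$.*

*Proof.* Let $\mathcal K$ consist of the products $\prod_{i\ge1}K_i$, with weights added over the factors, as follows. If $P_i$ is small, $K_i$ is any normal subgroup of $P_i$, with weight $\log_2|K_i|$. If $P_i$ is a giant, $K_i$ is either trivial, with weight $0$, or a special $\operatorname{Alt}(\Delta)$, with weight $(|\Delta|-s_i)^2$. Take $\theta=1/(2n^2)$.

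We verify (4). Distinct conjugates $K,K'$ differ in a nonempty set $I$ of giant coordinates. For $i\in I$, write $K_i=\operatorname{Alt}(\Delta)$ and $K_i'=\operatorname{Alt}(\Delta')$, and put
$$s=|\Delta|,\quad a=|\Delta\setminus\Delta'|,\quad c_i=a/s\le1/3,\quad D_i=\operatorname{Alt}(\Delta\cap\Delta'),\quad L_i=\operatorname{Alt}(\Delta\cup\Delta').$$

First, $\|\pi_{K_i}\pi_{K_i'}-\pi_{L_i}\|\le c_i$. Indeed, computed in the regular representation of $L_i$, this norm is the maximal correlation between two random disjoint $a$-tuples of distinct points from an $(s+a)$-set. It is therefore the second normalized singular value of the Kneser graph on $a$-subsets. That graph has eigenvalues $(-1)^j\binom{s-j}{a-j}$ for $0\le j\le a$, which gives $a/s$.

Choose $\omega\in[0,1]$ uniformly at random. Obtain $K^\omega$ from $K$ by replacing $K_i$, for each $i\in I$, by $D_i$ if $\omega\le(1+c_i)/2$ and by $L_i$ otherwise. We claim that
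$$\pi_K+\pi_{K'}\le2\,\mathbb E\,\pi_{K^\omega}. \tag{7}$$
The projections $\pi_{D_i},\pi_{L_i}$ for $i\in I$ and $\pi_{K_i}$ for $i\notin I$ commute with one another and with both sides of (7). Consider a joint eigenspace. Both sides vanish there unless all the $\pi_{D_i}$, and all the $\pi_{K_i}$ with $i\notin I$, equal $1$.

In that case let $I'=\{i\in I:\pi_{L_i}=0\}$. If $I'$ is empty, the right side is $2$. Otherwise it is $1+\min_{I'}c_i$, while the left side is at most $1+\|\pi_K\pi_{K'}\|\le1+\prod_{I'}c_i$. This proves (7).

If $D_i$ is too small to be special, replace it by the trivial group; this only increases the projection. With $z=s-s_i\le s/4$, we have
$$(1+c_i)\max(z-a,0)^2+(1-c_i)(z+a)^2\ge2z^2+1.$$
For $a\le z$ the left side equals $2z^2+a^2(2-4z/s)$, and for $a>z$ it is at least $\frac23(2z+1)^2$. So $2\,\mathbb E\,w(K^\omega)\ge2w(K)+1$. Together with (7), this proves (4).

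Let $Q_1$ be the bound in Lemma 6.2. For active $u$, let $H_u$ be generated by the elements $g\in N_G(K_u)$ with $|gu-u|\le\theta/Q_1$. Then $K_u\le H_u$, and $\delta_u\ge1/Q$ outside $H_u$.

Let $F\le H_u$ be special. In the giant case, its $H_u$-conjugates generate $\operatorname{Alt}(\Delta)$ for an $H_u$-orbit $\Delta$, and we replace $F$ by this group. Then $FK_u\in\mathcal K$, and by Lemma 6.2 every element of $F$ moves $u$ by at most $\theta$. Lemma 4.4(b) forces $F\le K_u$.

Thus, for $H=\bigcap H_u$, the normal subgroup $H^*$ fixes all the vectors $u$ concerned. Apply Corollary 4.3. ∎

To measure progress, define the *mass* of a nontrivial transitive group $P$ of degree $k$ by
$$\mu(P)=k^2\cdot\begin{cases}|P|&\text{if }|P|\le W,\\3W&\text{if }P\text{ is a giant},\\2W&\text{otherwise.}\end{cases}$$
The mass of any permutation group is the sum of the masses of its nontrivial transitive constituents.

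**Lemma 6.4.** *For every $H\le G$, the group $H/H^*$ is a section of $P_0\times G_1$, where $G_1$ has degree at most $\sum_{i\ge1}k_i$, orbits of size at most $\max_{i\ge1}k_i$, and mass at most $0.9\sum_{i\ge1}\mu(P_i)$.*

*Proof.* Let $H_i$ be the projection of $H$ to $P_i$. Divide the indices $i\ge1$ into three types.

*Type 1: $H$ contains a special subgroup $F_i\le P_i$.* Take $F_i$ maximal. If $P_i$ is small, then $H_i/F_i$ is a section of a point stabilizer in $P_i$. If $P_i$ is a giant and $F_i=\operatorname{Alt}(\Delta)$, then $H_i/F_i$ embeds in $S_2\times S_{k_i-|\Delta|}$. In either case the new group has mass at most $\mu(P_i)/2$.

*Type 2: $i$ is not of type 1, and $\mu(H_i)\le0.8\mu(P_i)$.*

*Type 3: all other indices.* If $P_i$ is small, then $H_i=P_i$; let $\Delta_i$ be its domain. If $P_i$ is a giant, the definition of mass shows that $H_i$ induces a giant on an orbit $\Delta_i$ of size greater than $s_i$.

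Let $i$ be of type 3, and let $F$ be a minimal normal subgroup of the group induced on $\Delta_i$. Suppose that the kernel of $H$ on each other orbit induced a group containing $F$ on $\Delta_i$. Since $F$ is perfect, taking commutators would give $F\le H$, making $i$ of type 1. So for each $F$ some other orbit fails this condition. Hence there are at most two other orbits such that any element of $H$ trivial on them is trivial on $\Delta_i$.

These dependencies define a loopless digraph of out-degree at most $2$ on the type 3 indices. Such a digraph is $5$-colourable. Delete the orbits $\Delta_i$ in the colour class with the largest $\sum\mu(P_i)$. The action of $H$ remains faithful, and each affected index retains mass at most $\mu(P_i)/16$. So the type 3 indices retain at most $13/16$ of their total mass.

Embed $H$ in the product of $P_0$ and the resulting projections, and factor out the groups $F_i$. ∎

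**Proof of Proposition 6.1.** For $N\le n$, define the following maxima of $\log B$:

* $\Phi(N,s)$, over permutation groups of degree at most $N$ with orbits of size at most $s$;
* $\Psi(N,s)$, over groups $\prod_j\mathrm{AGL}_1(p_j)$ with primes $p_j\le s$ and $\sum p_j\le N$;
* $\alpha(N,s)$, over groups $\prod_jC_{p_j}^{r_j}$ with primes $p_j\le s$, exponents $r_j\ge2$ and $\sum p_j^{r_j}\le N$.

We claim that, for every integer $a\ge1$,
$$\Phi(N,s)\le\Psi(N,s)+(\log n)^{O(1)}\Big(\Phi(N,a)+\Phi\big(\tfrac N{a+1},\tfrac s{a+1}\big)+\alpha(N,s)+1\Big). \tag{8}$$

Consider a group $M\times G$ of degree at most $N$ with orbits of size at most $s$, where $M$ is a product of groups $\mathrm{AGL}_1(p)$. Initially $M=1$. We perform the following round of replacements, using Lemma 3.1(c) and (d). Costs are additive losses in $\log B$.

1. Enlarge $G$ to the product of its transitive constituents. For a constituent $P$ of degree $k>a$, choose a minimal block $\Delta$ with $|\Delta|>a$, and a maximal block $\Gamma\subsetneq\Delta$. Let $P^{(1)}\le P^{(2)}$ be the kernels of $P$ on the translates of $\Gamma$ and of $\Delta$. For $k\le a$, put $P^{(1)}=P^{(2)}=P$.

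   Then $P^{(1)}$ has orbits of size at most $a$. For $k>a$, the group $P/P^{(2)}$ has degree at most $k/(a+1)$, and $P^{(2)}/P^{(1)}$ embeds in the product of $k/|\Delta|$ copies of the primitive group induced on the translates of $\Gamma$ inside $\Delta$.

   So, at cost $\Phi(N,a)+\Phi(\frac N{a+1},\frac s{a+1})+O(1)$, we may replace $G$ by a product of primitive groups. The mass does not increase, because an imprimitive $P$ is replaced by sections of degree at most $k/2$ and total degree at most $k$.

2. Enlarge the affine factors of prime degree to $\mathrm{AGL}_1(p)$ and move them into $M$. Replace the other affine factors by their point stabilizers, at total cost $\alpha(N,s)+O(1)$. Give each non-giant factor of order greater than $W$ a faithful action of at most half its degree. Each factor treated in this step loses at least half its mass; here we use that affine groups have order at most $W$.

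3. Apply Lemmas 6.3 and 6.4 to the remaining factors, taking $P_0$ to be the product of $M$ and the groups from step 2. The cost is $\log Q$.

A round increases neither the degree nor the largest orbit size, and it multiplies $\mu(G)$ by at most $0.9$. Initially $\mu(G)\le3Wn^2$. So $G$ is trivial after $O(\log^2n)$ rounds, which proves (8).

Let $\gamma(N,s)$ be the logarithm of the largest order of a permutation of degree at most $N$ with cycles of length at most $s$. By the theorems of Chebyshev and Landau, $\gamma(N,s)\ll\min(s,\sqrt{N\log N})$. Proposition 5.1 for abelian groups, together with Lemma 3.1(d), shows that $\Psi$ and $\alpha$ are at most $2\gamma+O(\log n)$.

Now iterate (8) with $a=\lfloor\sqrt s\rfloor$. After $O(\log\log n)$ iterations we reach $s<2$, where $\Phi=0$. This gives the crude bound
$$\Phi(N,s)\le n^{o(1)}(\gamma(N,s)+1). \tag{9}$$

Apply (8) once more, with $N=s=n$ and $a=\lfloor n^{1/3}\rfloor$. By (9), both $\Phi$ terms on the right are at most $n^{1/3+o(1)}$. So is $\alpha(n,n)$, since only $O(n^{1/3})$ distinct primes can have squares summing to at most $n$. Hence, for some primes $p_j$ with $\sum p_j\le n$,
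$$\Phi(n,n)\le\log m(S_n)+\log\operatorname{lcm}_j(p_j-1)+n^{1/3+o(1)}.$$

It remains to show that $\log\operatorname{lcm}_j(p_j-1)\ll\sqrt n\log\log n$. Put $x=\sqrt n\log n$. At most $\sqrt n/\log n$ of the $p_j$ exceed $x$, and they contribute $O(\sqrt n)$. For the other $p_j$, the prime powers dividing $p_j-1$ that are at most $\sqrt n$, or are not prime, contribute $O(\sqrt n)$ in total by Chebyshev's bound.

Each remaining prime $q$ satisfies $hq+1=p_j\le x$ for some $h\le\log n$. For fixed $h$, the standard upper-bound sieve [HR] shows that the number of $q\le x/h$ with $q$ and $hq+1$ both prime is $O(x/(\varphi(h)\log^2n))$. These primes therefore contribute
$$\ll\frac x{\log n}\sum_{h\le\log n}\frac1{\varphi(h)}\ll\sqrt n\log\log n .\qquad∎$$

## 7. Proof of Theorem A

We use the following theorem of Breuillard, Green and Tao [BGT, Theorem 1.6].

> Let $X$ be a finite symmetric subset of a group, containing $1$, such that $X^2$ is covered by $k$ left translates of $X$. Then there are subgroups $L_0\trianglelefteq G_0$ such that $L_0\subseteq X^4$, the quotient $G_0/L_0$ is nilpotent of class $O_k(1)$, and $X$ is covered by $O_k(1)$ left cosets of $G_0$.

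Fix $\varepsilon>0$. All implied constants below depend only on $\varepsilon$.

**Choice of scale.** Let $v\in V$ be a unit vector. Put $X_\rho=\{g:|gv-v|\le\rho\}$, and let $s(\rho)$ be the largest order of a subgroup contained in $X_\rho$. Choose $\rho\in\{1,\frac12,\frac14,\dots\}$ to minimize $|X_\rho|\,s(\rho)\,\rho^{-1/\varepsilon}$. Then $\rho\ge|G|^{-2\varepsilon}$, and for every power of two $R\ge1$,
$$|X_\rho|\le R^{1/\varepsilon}|X_{\rho/R}|,\qquad s(\rho)\le R^{1/\varepsilon}s(\rho/R). \tag{10}$$

Let $X=X_{\rho/8}$. Take a maximal family of disjoint translates $xX_{\rho/16}$ with $x\in X^2$. They lie in $X_\rho$, so by (10) there are $O(1)$ of them. The corresponding sets $xX$ cover $X^2$. The theorem above now provides $G_0$ and $L_0\subseteq X_{\rho/2}$. Let the positive integer $c=O(1)$ bound both the class and the number of cosets.

Choose a power of two $R\in[80c,160c)$ and put $r=\rho/R$. Let $H_v=\langle X_{10r}\rangle$, and let $K_v\subseteq X_r$ be a subgroup of order $s(r)$.

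For $0\le i\le c$, the increasing sets $X_{10r}^iG_0$ each consist of at most $c$ cosets. So two consecutive ones coincide, and
$$[H_v:H_v\cap G_0]\le c .$$
In particular, $K_0=K_v\cap G_0$ has index at most $c$ in $K_v$. The subgroup $K_0L_0$ lies in $X_\rho$, so (10) gives
$$[L_0:L_0\cap K_v]=[K_0L_0:K_0]\le c\,s(\rho)/s(r)=O(1). \tag{11}$$

**The test set.** Put $u=(1+2r^2)\pi_{K_v}v$. Since $|v-\pi_{K_v}v|\le r$, we have $\langle u,v\rangle>1$ and $|u|^2\le1+5r^2$. For $g\notin H_v$ we have $|gu-u|\ge8r$, so
$$|(u+gu)/2|^2\le1-11r^2. \tag{12}$$

By compactness, we can choose finitely many such vectors $u$ so that every unit vector $v'$ has $|\langle u,v'\rangle|>1$ for one of them. By duality, these vectors and their $G$-translates form a test set. Write $H_u=H_v$, conjugating the attached subgroups for the translates. By (12), $\delta_u(g)\gg|G|^{-4\varepsilon}$ for $g\notin H_u$.

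Let $N_u$ and $L_u$ be the normal cores in $H_u$ of $H_u\cap G_0$ and $H_u\cap L_0$, respectively. Then:

* $[H_u:N_u]=O(1)$;
* $N_u/L_u$ is nilpotent of class at most $c$;
* all orbits of $L_u$ on the set $H_uu$ have size $O(1)$, by (11) and normality.

**Conclusion.** Take a family of active vectors, with $H$ and $K$ as in Corollary 4.3. Put $N=\bigcap N_u$ and $L=\bigcap L_u$. Both are normal in $H$.

Each of the groups $H/N$ and $L/(L\cap K)$ has a faithful permutation action with orbits of size $O(1)$. At most $\ell$ of these orbits already give a faithful action, so both groups embed in a symmetric group of degree $O(\ell)$. By Proposition 6.1, their values of $B$ are at most $\exp(O(\sqrt{\ell\log\ell}))\ll|G|^\varepsilon$.

The group $N/L$ is nilpotent of class at most $c$. Its exponent is the order of one of its elements, and so is at most $m(G)$. By Proposition 5.1, $B(N/L)\le m(G)\ell^{O(1)}$.

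Lemma 3.1 now gives $B(H/K)\ll m(G)|G|^{2\varepsilon}\ell^{O(1)}$. By Corollary 4.3,
$$\beta(G)\le B(G)\ll m(G)\,|G|^{7\varepsilon}.$$
Since $\varepsilon$ was arbitrary, this and Lemma 2.1 prove Theorem A. ∎
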